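\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\Zl{{\Z_\ell}}
\def\Ql{{\Q_\ell}}
\def\Fbar{{\overline{F}}}
\def\un{\mathrm{un}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Conf{\operatorname{Conf}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\divisor{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}

\begin{document}

\title{Galois Sections and Their Nilpotent Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected curve of genus $g\ge 2$ over a number field $k$, and let $\pi$ be its geometric fundamental group. A point $x\in X(k)$ determines a $\pi$-conjugacy class of sections $s_x$ of
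$$
1\to \pi\to\pi_1(X)\to G_k\to 1.
$$
Grothendieck's Section Conjecture \cite{grothendieck} predicts that there are no other sections.

The general methods for studying sections replace $\pi$ by something nilpotent. Ellenberg \cite{ellenberg} uses its lower central series, and Kim \cite{kim} uses its $\ell$-adic unipotent completion $\pi^\un$. Hain's theorem on the generic pointed curve \cite{hain} is also a statement about $\pi^\un$; the profinite statement was obtained only recently, by Luo and Watanabe \cite{luo-watanabe}. These replacements discard every Galois covering of $X$ whose degree is not a power of $\ell$. One therefore has to ask whether they can determine a section. In this paper we show that they can, for every curve over every number field.

Denote the maximal pro-$\ell$ quotient of $\pi$ by $\Delta(X)$, and the corresponding quotient of $\pi_1(X)$ by $\Pi(X)$. A section $s$ is a {\em Selmer section} if, for each finite place $v$, its restriction to $G_{k_v}$ is the section of a point $x_v(s)\in X(k_v)$. This point is unique. The $p$-adic section conjecture, proved in \cite{openai}, says that every section is a Selmer section. We do not use that result in any proof. It allows the word ``Selmer'' to be deleted from each statement below.

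\begin{bigtheorem}
\label{thm:main}
Suppose that $\ell\in\{2,3,5\}$. If two Selmer sections of $\pi_1(X)\to G_k$ induce $\Delta(X)$-conjugate sections of $\Pi(X)\to G_k$, then they are $\pi$-conjugate. In particular, a Selmer section comes from a rational point if and only if its pro-$2$ quotient does.
\end{bigtheorem}

Thus a section is determined by its images in the nilpotent quotients of $\pi$, even in those that are $2$-groups. By contrast, Hoshi \cite{hoshi} has shown that the pro-$\ell$ analogue of the Section Conjecture is false in general.

Theorem~\ref{thm:main} is deduced from a result about curves over finite fields. Set $M=4,3,5$ according as $\ell=2,3,5$.

\begin{bigtheorem}
\label{thm:finite}
Suppose that $g\ge2$, that $\ell\in\{2,3,5\}$, and that $N\ge 8g+4$ is a power of $\ell$. There is a constant $p_0(g)$ with the following property. Let $p\ge p_0(g)$ be a prime with $p\equiv 1\bmod N$. Let $X$ be a curve of genus $g$ over $\F_p$ whose jacobian has all of its $M$-torsion defined over $\F_p$. Then distinct points of $X(\F_p)$ have non-conjugate Frobenius elements in $\Pi(X)$.
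\end{bigtheorem}

For the full fundamental group the corresponding statement is immediate, since $X(\F_p)$ injects into the jacobian $J(\F_p)$. Sa\"idi and Tamagawa \cite{saidi-tamagawa} treat pro-$\Sigma$ fundamental groups for large sets of primes $\Sigma$. For a single prime the jacobian does not suffice, as the $\ell$-part of $J(\F_p)$ can be far smaller than $X(\F_p)$.

The next result passes from $\Delta(X)$ to $\pi^\un$. Given a base point in $X(k)$, each section $s$ has a class $c(s)\in H^1(G_k,\pi^\un(\Ql))$.

\begin{bigtheorem}
\label{thm:unipotent}
Suppose that $\ell\in\{2,3,5\}$, that $s$ is a Selmer section, and that $x\in X(k)$. If $c(s)=c(s_x)$, and if $x_v(s)=x$ for one place $v$ dividing $\ell$, then $s$ is conjugate to $s_x$.
\end{bigtheorem}

Betts, Kumpitsch and L\"udtke \cite{bkl} showed that all Selmer sections of a curve over $\Q$ are geometric if Kim's conjecture \cite{bdkw} holds for a set of primes of density one. Theorem~\ref{thm:unipotent} needs only one prime, but it requires control of the global class $c(s)$ as well as of the local point. Corollary~\ref{cor:kim} obtains this control from a vanishing hypothesis in Galois cohomology. For some curves no such hypothesis is needed.

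\begin{bigtheorem}
\label{thm:two}
Suppose that $k=\Q$, that $[\Q(J[2]):\Q]$ is a power of $2$, and that $X$ has good reduction outside $\{2,q\}$, where $q$ is a prime with $q\equiv\pm3\bmod 8$.
\begin{enumerate}
\item A Selmer section $s$ is determined up to conjugacy by $x_2(s)\in X(\Q_2)$.
\item If, in addition, $X(\Q)$ is non-empty, the $2^\infty$-Selmer group of $J$ is finite, and $J(\Q_2)$ has no non-zero point of odd order, then every Selmer section comes from a rational point.
\end{enumerate}
\end{bigtheorem}

The second assertion assumes nothing about the odd part of the Tate--Shafarevich group; compare \cite[\S8]{stoll}.

These results fall short of the Section Conjecture. They reduce it to showing that the pro-$2$ quotient of a section is geometric, and we do not prove that in general. The restriction on $\ell$ is also a limitation of the method, which needs the modular curve $X(M)$ to have genus zero.

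The proof of Theorem~\ref{thm:finite} has three steps. Suppose that $x$ and $y$ have conjugate Frobenius elements. We first count points on coverings of configuration spaces. This extends $x\mapsto y$ to a permutation $\sigma$ of all points of bounded degree, and $\sigma$ is induced by an automorphism of the pro-$\ell$ fundamental group of their complement. The counting argument is adapted from Tamagawa \cite{tamagawa}, and the use of configuration spaces follows Mochizuki's theory of cuspidalization \cite{mochizuki}. Next we use Drinfeld's construction of elliptic curves from rank $2$ local systems to show that $\sigma$ preserves many linear equivalences. Finally, a polynomial argument modelled on those of Carlitz \cite{carlitz} and McConnel \cite{mcconnel} shows that $\sigma$ agrees on $X(\F_p)$ with an automorphism of $X$.

\bigskip
\noindent{\em Convention:} A curve denoted $X$ is always smooth, projective and geometrically connected of genus $g\ge 2$, and $J$ is its jacobian. Sections and cocycles are continuous.

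\section{Fundamental Groups and Frobenius Elements}

Suppose that $V$ is a smooth, geometrically connected variety over a field $F$ in which $\ell$ is invertible. As for $X$, we have the extension
$$
1\to\Delta(V)\to\Pi(V)\to G_F\to 1
$$
in which $\Delta(V)$ is the maximal pro-$\ell$ quotient of $\pi_1(V_\Fbar)$. Denote the covering that corresponds to an open subgroup $H$ of $\Pi(V)$ by $V_H$.

Now suppose that $F$ is finite. A point of $V(F)$ determines a conjugacy class in $\Pi(V)$, whose members are its {\em Frobenius elements}. They lie over the Frobenius of $G_F$. Two points of $V(F)$ will be called {\em equivalent} if they have the same Frobenius elements. Morphisms of $F$-varieties preserve equivalence.

The following criterion is due to Tamagawa \cite[\S2]{tamagawa}.

\begin{lemma}
\label{lem:tamagawa}
Suppose that $S\subseteq V(F)$ and that $\phi\in\Pi(V)$ lies over the Frobenius of $G_F$. Then $\phi$ is a Frobenius element of a point of $S$ if and only if, for every open subgroup $H$ containing $\phi$, some point of $V_H(F)$ lies over $S$.
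\end{lemma}

\begin{proof}
The set $\Phi$ of Frobenius elements of points of $S$ is compact. A point of $V_H(F)$ lies over $S$ exactly when $\Phi\cap H$ is non-empty. If this holds for all $H\ni\phi$, then $\Phi$ meets their intersection. The intersection is the closed subgroup generated by $\phi$, which maps isomorphically onto $G_F$. So $\phi\in\Phi$. The converse is clear.
\end{proof}

\section{Configuration Spaces}
\label{sec:conf}

In this section $X$ is defined over a finite field $F$, and $\ell$ is any prime that is invertible in $F$. For a finite \'etale $F$-scheme $A$, denote the variety of closed immersions $A\to X$ by $\Conf_A$. Over $\Fbar$ it becomes the usual configuration space $\Conf_n$ of $n=\deg A$ ordered points of $X$.

\begin{lemma}
\label{lem:extension}
Suppose that $A\subseteq B$ are finite \'etale $F$-schemes and that $a,b\in\Conf_A(F)$ are equivalent. Then every extension $\tilde a\in\Conf_B(F)$ of $a$ is equivalent to an extension $\tilde b\in\Conf_B(F)$ of $b$.
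\end{lemma}

\begin{proof}
Call a bounded complex of $\ell$-power torsion sheaves on a connected $\Fbar$-variety {\em unipotent} if its cohomology sheaves are finite successive extensions of the constant sheaf $\F_\ell$. Equivalently, they are finite and locally constant, and their monodromy groups are $\ell$-groups. If two terms of a distinguished triangle are unipotent, then so is the third.

Consider a projection $r:\Conf_{n+1}\to\Conf_n$. Its source is the complement of $n$ disjoint sections of $\Conf_n\times X_\Fbar$. So $Rr_!\F_\ell$ lies in a triangle whose other two terms are constant, and is therefore unipotent. It follows that $Rr_!$ preserves unipotent complexes.

Let $H$ be an open subgroup of $\Pi(\Conf_B)$, let $W\to\Conf_B$ be the corresponding covering, and let $\rho:W\to\Conf_A$ be the projection. The direct image of $\Z/\ell^j$ under $W\to\Conf_B$ is unipotent over $\Fbar$. By the previous paragraph, $R\rho_!(\Z/\ell^j)$ is also unipotent over $\Fbar$. Consequently each $R^i\rho_!\Ql$ is lisse, and its monodromy representation factors through $\Pi(\Conf_A)$. Since $a$ and $b$ are equivalent, the Lefschetz trace formula gives
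$$
|\rho^{-1}(a)(F)|=|\rho^{-1}(b)(F)|.
$$

Fix a Frobenius element $\phi$ of $\tilde a$. The left-hand side is positive whenever $H$ contains $\phi$. Now apply Lemma~\ref{lem:tamagawa}, taking $S$ to be the set of extensions of $b$.
\end{proof}

Fix an integer $R\ge1$. Let $Z$ be the reduced subscheme of $X$ that consists of all closed points of degree $\le R$, and set $U=X-Z$. Each $z\in Z(\Fbar)$ determines a $\Delta(U)$-conjugacy class of inertia homomorphisms $\Zl(1)\to\Delta(U)$. Since $U$ is hyperbolic, the decomposition groups of $z$ in $\Pi(U)$ are the normalizers of its inertia groups.

\begin{proposition}
\label{prop:alpha}
If $x,y\in X(F)$ are equivalent, then there are an automorphism $\sigma$ of the $F$-scheme $Z$ and an automorphism $\alpha$ of $\Pi(U)$ over $G_F$ such that:
\begin{enumerate}
\item $\sigma x=y$, and $\sigma z$ is equivalent to $z$ for all $z\in X(F)$;
\item for all $z\in Z(\Fbar)$, $\alpha$ takes the inertia homomorphisms and decomposition groups of $z$ to those of $\sigma z$;
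\item for each finite extension $F'$ of $F$, $\alpha$ permutes the Frobenius elements of the points of $U(F')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a\in\Conf_Z(F)$ be the inclusion. Lemma~\ref{lem:extension}, applied to $\{x\}\subseteq Z$, gives a point $b\in\Conf_Z(F)$ that is equivalent to $a$ and satisfies $b(x)=y$. A closed immersion preserves the degrees of closed points, so $b$ maps $Z$ isomorphically onto itself. Let $\sigma$ be this automorphism. Evaluation at $z\in X(F)$ is a morphism $\Conf_Z\to X$ that takes $a$ to $z$ and $b$ to $\sigma z$. This proves (1).

Set $W=\Conf_{Z\sqcup\Spec F}$. The fibers of $W\to\Conf_Z$ over $a$ and $b$ both equal $U$. By \cite[Prop.~2.2]{mochizuki-tamagawa}, each of them gives an exact sequence
$$
1\to\Delta(U)\to\Delta(W)\to\Delta(\Conf_Z)\to1.
$$
The two fibers therefore identify $\Pi(U)$ with the inverse images in $\Pi(W)$ of the closed subgroups generated by Frobenius elements $\phi_a$ and $\phi_b$. Choose $\gamma\in\Delta(W)$ whose image conjugates $\phi_a$ to $\phi_b$. Define $\alpha$ to be conjugation by $\gamma$.

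For $z\in Z(\Fbar)$, let $E_z$ be the divisor $\{(j,w):w=j(z)\}$ of $(\Conf_Z\times X)_\Fbar$. It is a section over $(\Conf_Z)_\Fbar$, so its decomposition group in $\Delta(W)$ surjects onto $\Delta(\Conf_Z)$. This decomposition group centralizes inertia. The inertia homomorphisms of $E_z$ thus form a single conjugacy class under the kernel $\Delta(U)$, and $\gamma$ preserves this class. Since $E_z$ meets the two fibers transversally at $z$ and at $\sigma z$, assertion (2) follows.

Suppose that $H$ is an open subgroup of $\Pi(U)$ whose image in $G_F$ is $G_{F'}$. Then $U_H$ is an affine curve, geometrically connected over $F'$. Poincar\'e duality gives
$$
H^1_c(U_H\otimes_{F'}\Fbar,\Ql)\cong (H\cap\Delta(U))^{\mathrm{ab}}\otimes\Ql(-1).
$$
The trace formula now shows that $|U_H(F')|=|U_{\alpha(H)}(F')|$. Assertion (3) follows from Lemma~\ref{lem:tamagawa}.
\end{proof}

\begin{lemma}
\label{lem:kummer}
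Suppose that $u,u'\in\O(U)^\times$ satisfy $\divisor u'=\sigma(\divisor u)$. Then the image of $u'(\sigma z)/u(z)$ in $F^\times\otimes\Zl$ is the same for all $z\in X(F)$ outside the support of $\divisor u$.
\end{lemma}

\begin{proof}
Let $[u]$ and $[u']$ be the Kummer classes in $H^1(\Pi(U),\Zl(1))$. By Proposition~\ref{prop:alpha}(2), the class $\alpha^\ast[u']-[u]$ vanishes on all inertia groups. Its restriction to $\Delta(U)$ is therefore a Frobenius invariant element of $H^1(X_\Fbar,\Zl(1))$. This group is torsion free of weight $-1$, so the restriction is zero. Hence $\alpha^\ast[u']-[u]$ comes from $H^1(G_F,\Zl(1))=F^\times\otimes\Zl$. To finish, restrict it to a decomposition group of $z$.
\end{proof}

\section{Elliptic Curves and Linear Equivalence}
\label{sec:linear}

In this section and the next, $F=\F_p$ and the hypotheses of Theorem~\ref{thm:finite} are in force. Set
$$
d=2g+1,\qquad m=(p-1)/N.
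$$
The phrase ``since $p$ is large'' will refer to a lower bound that depends only on $g$.

We will use the following consequence of Drinfeld's work \cite{drinfeld}. It is stated in this form by Snowden and Tsimerman \cite{snowden-tsimerman}.

\begin{theorem}[Drinfeld]
\label{thm:drinfeld}
Let $U$ be a smooth affine curve over a finite field in which $\ell$ is invertible. Let $L$ be a lisse $\Ql$-sheaf of rank $2$ on $U$ that is geometrically absolutely irreducible and has determinant $\Ql(1)$. Suppose that its Frobenius traces lie in $\Q$, and that inertia acts through an infinite group at some point at infinity. Then $L\cong V_\ell E$ for an elliptic curve $E$ over $U$.
\end{theorem}

\subsection{The modular curve}

Fix a primitive $M$th root of unity in $F$. Let $X(M)$ be the compactified moduli curve over $F$ of elliptic curves with a full level $M$ structure of this Weil pairing. Let $T$ be the $\ell$-adic Tate module of the universal elliptic curve. We recall some standard facts; see \cite{katz-mazur}.

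The curve $X(M)$ is isomorphic to $\P^1$, and all of its cusps are rational. It has at least $(p-1)/12$ supersingular geometric points. The sheaf $T/MT$ is the constant sheaf $(\Z/M)^2$. The geometric monodromy group of $T$ is the level $M$ subgroup of $\mathrm{SL}_2(\Zl)$, which is a pro-$\ell$ group.

Fix a generator of $\Zl(1)$. The corresponding generator $\tau$ of inertia at a cusp acts on $T$ by a non-trivial unipotent element that is congruent to $1$ mod $M$. Set
$$
\nu=(\tau-1)/M \bmod M.
$$
This endomorphism of $(\Z/M)^2$ depends only on the cusp. Cusps correspond to pairs $\pm v$ of primitive vectors. Up to a unit that is the same for all cusps, $\nu$ is the map $w\mapsto\langle w,v\rangle v$. For $M=3,4,5$ this map determines $\pm v$. So distinct cusps have distinct invariants $\nu$.

\subsection{Transport of a pencil}

There are only finitely many $F$-morphisms $X\to X(M)$ of degree $d$. Choose $R\ge d$ so large that $Z$ contains the inverse images of the supersingular points under all of them. Suppose that $x,y\in X(F)$ are equivalent, and fix $\sigma$ and $\alpha$ as in Proposition~\ref{prop:alpha}.

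\begin{proposition}
\label{prop:linear}
Suppose that $f:X\to\P^1$ has degree $d$ and is unramified over $c_1,c_2\in\P^1(F)$. Then $\sigma(f^\ast c_1)$ and $\sigma(f^\ast c_2)$ are linearly equivalent.
\end{proposition}

\begin{proof}
We may assume that $c_1\neq c_2$. There are $p-1$ isomorphisms $\P^1\to X(M)$ that take $c_1$ and $c_2$ to two given cusps. At most one of them takes a given branch value of $f$ to a given third cusp. There are at most $2g-2+2d$ branch values. Since $p$ is large, we may therefore regard $f$ as a map to $X(M)$ that is unramified over every cusp, and $c_1,c_2$ as cusps. Let $C$ and $\Sigma$ be the sets of cusps and of supersingular points in $X(M)(\Fbar)$. Their inverse images lie in $Z$.

Regard $f^\ast T$ as a representation of $\Pi(U)$, and let $T'$ be its composition with $\alpha^{-1}$. Then $T'$ has determinant $\Zl(1)$, its geometric monodromy group is open in $\mathrm{SL}_2(\Zl)$, and $T'/MT'$ is constant. By Proposition~\ref{prop:alpha}(2), it is ramified exactly along $\sigma f^{-1}(C)$, where inertia has infinite image. By Proposition~\ref{prop:alpha}(3), its Frobenius trace at each point of $U$ is that of an ordinary elliptic curve.

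Theorem~\ref{thm:drinfeld} gives an elliptic curve $E$ over $U$ with $V_\ell E\cong T'\otimes\Ql$. After an isogeny we have $T_\ell E\cong T'$. Then $E[M]$ is constant, so $E$ is classified by a non-constant morphism $f':X\to X(M)$, and
\begin{equation}
\label{eqn:iso}
f'^\ast T\cong T'.
\end{equation}
The pullback of $T$ along the Frobenius of $X(M)$ is isomorphic to $T$. We may thus assume that $f'$ is separable.

An elliptic curve over a finite field is supersingular if and only if its Frobenius trace is divisible by $p$. Comparing inertia and Frobenius traces at points of $Z$, and using that $E$ is ordinary on $U$, we obtain
$$
f'^{-1}(C)=\sigma f^{-1}(C),\qquad f'^{-1}(\Sigma)=\sigma f^{-1}(\Sigma).
$$

Set $d'=\deg f'$ and $n=|\Sigma|$. The second equality implies that $|f'^{-1}(\Sigma)|\le nd$. The Riemann--Hurwitz formula then gives
$$
2g-2\ \ge\ -2d'+n(d'-d).
$$
Since $p$ is large, $n>2d+2g$, and so $d'\le d$. The first equality says that $|f'^{-1}(C)|=d\,|C|$. Hence $d'=d$, and $f'$ is unramified over $C$.

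Both maps are now unramified over the cusps. So the invariant $\nu$ of $f^\ast T$ at $z\in f^{-1}(C)$ is that of the cusp $f(z)$, and similarly for $f'$. Reducing (\ref{eqn:iso}) mod $M$ gives an automorphism of $(\Z/M)^2$. By Proposition~\ref{prop:alpha}(2), it conjugates the invariant of $f'(\sigma z)$ to the invariant of $f(z)$, for all $z\in f^{-1}(C)$. Since these invariants distinguish the cusps, $\sigma$ takes each cuspidal fiber of $f$ onto a cuspidal fiber of $f'$. Any two such fibers of $f'$ are linearly equivalent.
\end{proof}

\section{Proof of Theorem~\ref{thm:finite}}

Since $p$ is large and $N\ge4d$, the Weil bounds imply that
\begin{equation}
\label{eqn:weil}
|X(F)|>\max(2md,\,d^2)
\end{equation}
and that $X$ has a closed point $D$ of degree $d$. Then $\sigma D$ is also a closed point of degree $d$. Functions in $H^0(X,\O(D))$ and in $H^0(X,\O(\sigma D))$ are regular at all rational points.

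\begin{proposition}
\label{prop:carlitz}
For each $f\in H^0(X,\O(D))$ there is a unique $f^\sigma\in H^0(X,\O(\sigma D))$ such that $f^\sigma(\sigma z)=f(z)$ for all $z\in X(F)$.
\end{proposition}

\begin{proof}
Uniqueness follows from (\ref{eqn:weil}). For existence we may assume that $f$ is not constant. It then has degree $d$ and is unramified over $\infty$.

Suppose that $c\in F$ is not a branch value of $f$. By Proposition~\ref{prop:linear}, there is a function $u_c$ whose divisor is $\sigma(\divisor(f-c))$. It lies in $H^0(X,\O(\sigma D))$. The $m$th power map of $F^\times$ factors through $F^\times\otimes\Zl$. So Lemma~\ref{lem:kummer} gives $\kappa_c\in F^\times$ such that
$$
(f(z)-c)^m=\kappa_c\,u_c(\sigma z)^m\qquad\text{for all } z\in X(F).
$$
When $f(z)=c$, this holds because both sides vanish.

Since $p$ is large, there are at least $m+1$ such $c$. Since $m<p$, the corresponding polynomials $(t-c)^m$ span all polynomials of degree $\le m$. Taking linear combinations, we obtain functions $v_1,\dots,v_m\in H^0(X,\O(m\,\sigma D))$ with
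$$
v_j(\sigma z)=f(z)^j\qquad\text{for all } z\in X(F).
$$
For $j<m$, the function $v_{j+1}-v_1v_j$ has at most $2md$ poles and vanishes on $X(F)$. By (\ref{eqn:weil}) it is zero. Thus $v_1^m=v_m$. Since $v_m$ has a pole of order at most $m$ at $\sigma D$, the pole of $v_1$ is at most simple. Take $f^\sigma=v_1$.
\end{proof}

The map $f\mapsto f^\sigma$ is linear and injective. Both spaces have dimension $g+2$, so it is an isomorphism. The divisors $D$ and $\sigma D$ are very ample. Corresponding bases therefore give imbeddings $\iota,\iota':X\to\P^{g+1}$ such that $\iota'(\sigma z)=\iota(z)$ for all $z\in X(F)$. Their images are integral curves of degree $d$ with more than $d^2$ points in common, and so are equal. Consequently $h=\iota'^{-1}\circ\iota$ is an automorphism of $X$ that agrees with $\sigma$ on $X(F)$.

It remains to show that $h$ is the identity. The difference of the sections of two rational points $z,z'$ has a class in $H^1(G_F,T_\ell J)=J(F)\otimes\Zl$, namely the image of $[z-z']$. By Proposition~\ref{prop:alpha}(1), it follows that $[h(z)-z]\in MJ(F)$ for all $z\in X(F)$.

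The map $X(F)\to J(F)/M$ that takes $z$ to $[z-x]$ is surjective. Indeed, each fiber is the image of the rational points of a geometrically connected \'etale covering of $X$ of degree $M^{2g}$, and such a covering has a rational point since $p$ is large. So $h$ acts trivially on $J(F)/M$.

This group is naturally isomorphic to the Frobenius coinvariants of $J[M]$, which by hypothesis are all of $J[M]$. Since $M\ge3$ and $g\ge2$, an automorphism of $X$ that acts trivially on $J[M]$ is the identity. Therefore $y=\sigma x=h(x)=x$. \qed

\section{Proof of Theorem~\ref{thm:main}}

We return to a number field $k$. We have to show that two Selmer sections whose local points are congruent at almost all places, in the sense of density, are conjugate. The argument is of a known type; compare Stoll \cite[\S3]{stoll} and Porowski \cite{porowski}.

For an abelian variety $A$ and a set of primes $P$, set $T_PA=\prod_{q\in P}T_qA$. Write $TA$ when $P$ is the set of all primes.

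\begin{lemma}
\label{lem:chebotarev}
Let $A$ be an abelian variety over a number field $K$, and let $\xi_1,\dots,\xi_n\in H^1(G_K,TA)$. Suppose that the following hold for every finite set of primes $P$:
\begin{enumerate}
\item the images $\xi_{i,P}\in H^1(G_K,T_PA)$ are unramified at all but finitely many places;
\item at each place in a set of density one, some $\xi_{i,P}$ is locally trivial.
\end{enumerate}
Then some $\xi_i$ is zero.
\end{lemma}

\begin{proof}
Suppose not, and choose $P$ so that no $\xi_{i,P}$ is zero. A torsion element of $H^1(G_K,T_PA)$ is the Kummer class of a $P$-primary torsion point of $A(K)$. If it is non-zero, it is non-zero at every finite place. We may therefore discard those $\xi_{i,P}$ that are torsion, without affecting (2).

Choose cocycles $a_i$ that represent the remaining classes. The sets
$$
\{\gamma\in G_K: a_i(\gamma)\in(\gamma-1)T_PA\}
$$
are closed and stable under conjugation. By (1), (2) and the Chebotarev density theorem, they cover $G_K$.

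Let $H$ be the kernel of the action of $G_K$ on $T_PA$. Each $a_i$ restricts to a homomorphism on $H$, and $H$ is the union of their kernels. One of these kernels is therefore open. Since $T_PA$ is torsion free, the corresponding $a_i$ vanishes on $H$. So its class is inflated from $G_K/H$.

By Bogomolov's theorem \cite{bogomolov}, the image of $G_K$ in each $\Aut T_qA$ contains an open group of homotheties. These images are virtually pro-$q$ and $P$ is finite. Hence $G_K/H$ contains multiplication by an integer $e>1$. This element is central, so $e-1$ annihilates $H^1(G_K/H,T_PA)$. Thus $\xi_{i,P}$ is torsion, which is a contradiction.
\end{proof}

Now let $s$ and $t$ be Selmer sections that become conjugate in $\Pi(X)$. Fix $N$ as in Theorem~\ref{thm:finite}. By compactness, it suffices to prove that a $\pi$-conjugate of $t$ takes values in $H$, for each open subgroup $H$ of $\pi_1(X)$ that contains $s(G_k)$. Equivalently, we must find a fixed point of $t(G_k)$ in the finite set $I=\pi_1(X)/H$.

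Let $Y\to X$ be the covering defined by $H$, and let $A$ be the jacobian of $Y$. Then $s$ is a Selmer section of $Y$. Choose a finite Galois extension $K$ of $k$ that contains $k(\mu_N,J[M])$ and is such that $t(G_K)$ acts trivially on $I$. Each $i=\gamma H\in I$, with $\gamma\in\pi$, gives a section $t_i=\gamma^{-1}t\gamma$ of $\pi_1(Y_K)\to G_K$. At a finite place $w$ of $K$, the local points $x_w(t_i)$, $i\in I$, are the distinct points of the fiber of $Y$ over $x_w(t)$.

Let $\xi_i\in H^1(G_K,TA)$ be the abelianized difference of $t_i$ and $s$. Its restriction to $w$ is the Kummer class of
$$
[x_w(t_i)-x_w(s)]\in A(K_w).
$$
So condition (1) of Lemma~\ref{lem:chebotarev} holds. The Kummer map of $A(K_w)$ is injective, so the $\xi_i$ are distinct. Conjugation by $s(\delta)$ shows that $\delta\xi_i=\xi_{t(\delta)i}$ for all $\delta\in G_k$.

The places $w$ of $K$ that have a prime residue field $\F_p$, with $p\ge p_0(g)$, have density one. Discard the finitely many at which $Y\to X$ does not extend to a finite \'etale map of smooth proper curves. At the others, the reductions of the points of $X(K_w)$ attached to $s$ and $t$ are equivalent, because $s$ and $t$ are conjugate in $\Pi(X)$. By Theorem~\ref{thm:finite}, these reductions are equal.

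It follows that, in $Y$, the point $x_w(s)$ has the same reduction as one of the $x_w(t_i)$. For this $i$, the class $\xi_{i,P}$ is trivial at $w$ whenever $p\notin P$. This is condition (2).

By Lemma~\ref{lem:chebotarev}, there is an $i$ with $\xi_i=0$. This $i$ is unique, and is therefore fixed by $t(G_k)$. \qed

\section{Unipotent Fundamental Groups}

\subsection{Preliminaries}

Set $V=T_\ell J\otimes\Ql$. Denote by $U_n$ the quotient of $\pi^\un$ by the $(n+1)$st term of its lower central series. The kernel $W_n$ of $U_n\to U_{n-1}$ is a $\mathrm{GSp}(V)$-subquotient of $V^{\otimes n}$, and so is a direct summand of it. The map $\Delta(X)\to\pi^\un(\Ql)$ is injective, because the lower central quotients of $\Delta(X)$ are torsion free \cite{labute}.

\begin{lemma}
\label{lem:invariants}
Suppose that $v$ is a finite place of $k$, and let $G_{k_v}$ act on $\pi^\un$ through a section. Then it has no non-trivial fixed point in $\pi^\un(\Ql)$ or in any $U_n(\Ql)$.
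\end{lemma}

\begin{proof}
It suffices to show that $V^{\otimes n}$ has no invariants when $n\ge1$. The Weil--Deligne representation attached to $V$ at $v$ is pure of weight $-1$. This is due to Grothendieck when $v\nmid\ell$; for $v\mid\ell$, see \cite{coleman-iovita}. So the kernel of the monodromy operator on the $n$th tensor power has Frobenius weights $\le-n$. An invariant vector would give an element of this kernel of weight $0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unipotent}}

Take $x$ as the base point, and let $G_k$ act through $s_x$. Since $x_v(s)=x$, we may conjugate $s$ so that it equals $s_x$ on $G_{k_v}$. Let $a:G_k\to\Delta(X)$ be the cocycle induced by $\gamma\mapsto s(\gamma)s_x(\gamma)^{-1}$.

Since $c(s)=c(s_x)$, there is $u\in\pi^\un(\Ql)$ such that $a(\gamma)=u^{-1}\gamma(u)$ for all $\gamma$. As $a$ is trivial on $G_{k_v}$, Lemma~\ref{lem:invariants} implies that $u=1$. So $s$ and $s_x$ have the same image in $\Pi(X)$, and Theorem~\ref{thm:main} applies. \qed

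\subsection{The Chabauty--Kim locus}

Suppose that $k=\Q$ and that $X(\Q)$ is non-empty. Recall from \cite{bdkw} that $X(\Ql)_n$ is the set of points of $X(\Ql)$ whose class in $H^1(G_{\Ql},U_n)$ is the restriction of a global class that comes from a local point at every prime. Kim's conjecture is that $X(\Ql)_n=X(\Q)$ for large $n$.

\begin{corollary}
\label{cor:kim}
Suppose that $\ell\in\{2,3,5\}$ and that $X$ has potentially good reduction at all primes other than $\ell$. Assume that:
\begin{enumerate}
\item $X(\Ql)_n=X(\Q)$ for some $n$;
\item the map $H^1(G_\Q,W_j)\to\prod_pH^1(G_{\Q_p},W_j)$ is injective for all $j\ge1$.
\end{enumerate}
Then every Selmer section comes from a rational point.
\end{corollary}

For $j\ge2$, the second hypothesis is predicted by the conjectures of Jannsen \cite{jannsen}.

\begin{proof}
Let $s$ be a Selmer section. Then $x:=x_\ell(s)$ lies in $X(\Ql)_n$, and so is rational. With $x$ as the base point, $c(s)$ is trivial at $\ell$.

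At a prime $p\neq\ell$, the class $c(s)$ becomes unramified over a finite Galois extension of $\Q_p$. It is trivial there, since Frobenius has no eigenvalue $1$ on any $W_j$. The trivialization is unique by Lemma~\ref{lem:invariants}, so it descends to $\Q_p$.

Suppose that the image of $c(s)$ in $H^1(G_\Q,U_{j-1})$ is trivial. Its image in $H^1(G_\Q,U_j)$ then comes from a class in $H^1(G_\Q,W_j)$. This class is locally trivial by Lemma~\ref{lem:invariants}, and hence zero. By induction, $c(s)$ is trivial in every $U_j$. The trivializations are unique, and therefore compatible. So $c(s)$ is trivial, and Theorem~\ref{thm:unipotent} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:two}}

Take $\ell=2$. Let $\Gamma$ be the Galois group of the maximal pro-$2$ extension of $\Q$ that is unramified outside $\{2,q,\infty\}$. Its Frattini quotient is the Galois group of $\Q(\sqrt{-1},\sqrt2,\sqrt q)$. Since $q\equiv\pm3\bmod 8$, the classes of $-1$, $2$ and $q$ are independent in $\Q_2^\times/\Q_2^{\times2}$. So $G_{\Q_2}$ surjects onto the Frattini quotient, and hence onto $\Gamma$.

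Suppose that $s$ and $t$ are Selmer sections with $x_2(s)=x_2(t)$. After conjugation, they agree on $G_{\Q_2}$. Their difference cocycle, together with the action defined by $t$, gives a homomorphism
$$
G_\Q\to\Delta(X)\rtimes\Aut\Delta(X).
$$
The kernel of $\Aut\Delta(X)\to\Aut J[2]$ is a pro-$2$ group, so the image of this homomorphism is pro-$2$. It is unramified at every odd prime of good reduction, as $s$ and $t$ come from local points there. It therefore factors through $\Gamma$. Since the cocycle is trivial on $G_{\Q_2}$, it is trivial on $G_\Q$. Assertion (1) now follows from Theorem~\ref{thm:main}.

To prove (2), choose $b\in X(\Q)$ and let $s$ be a Selmer section. The abelianized difference of $s$ and $s_b$ is a class in $H^1(G_\Q,T_2J)$ that satisfies the Selmer condition at every prime. Since the $2^\infty$-Selmer group is finite, this class is torsion. It is thus the Kummer class of a point $Q\in J(\Q)$.

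Since $J(\Q_2)$ has no non-zero point of odd order, it injects into $H^1(G_{\Q_2},T_2J)$. So $[x_2(s)-b]=Q$, and $x_2(s)$ is a rational point of $X$. By (1), $s$ is conjugate to the section of this point. \qed

\end{document}
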